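\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage{fullpage}
\usepackage{hyperref}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\Com}{\mathbb{C}}
\newcommand{\Hyper}{\mathbb{H}}
\newcommand{\Hilbert}{\mathcal{H}}
\newcommand{\Dom}{\mathsf{D}}
\newcommand{\Ran}{\mathsf{R}}
\newcommand{\Alg}{\mathscr{A}}
\newcommand{\Blg}{\mathscr{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\der}{\mathrm{d}}
\newcommand{\sess}{\sigma_{\mathrm{e}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}{Remark}
\newtheorem{Assumption}{Assumption}
\numberwithin{equation}{section}

\begin{document}
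\title{Spectral stability under non-decaying complex perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that a bounded complex potential cannot remove the spectrum of the
Laplacian: for every $V\in L^\infty(\Real^d)$, the essential spectrum of
$-\Delta+V$ is non-empty and lies at Hausdorff distance at most
$Cd\,\|V\|_\infty$ from $[0,\infty)$. More generally, smallness of the
Birman--Schwinger operator at a single non-real point forces essential spectrum
nearby. We also treat ergodic backgrounds, Dirac operators and hyperbolic spaces.
Non-emptiness fails for potentials of arbitrarily slow growth and for non-local
perturbations of arbitrarily small norm.
\end{abstract}

\section{Introduction}

\subsection{Motivations}
Let $H_0$ be self-adjoint and let $V$ be bounded. By a Neumann series, every point
of $\sigma(H_0+V)$ is within distance $\|V\|$ of $\sigma(H_0)$. If $V$ is symmetric,
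the two operators can be interchanged, so every point of $\sigma(H_0)$ is also within
distance $\|V\|$ of $\sigma(H_0+V)$. Without symmetry this second half of spectral
stability is lost. The present paper asks whether it survives for Schr\"odinger
operators.
\begin{quote}
\emph{Can a bounded complex potential $V$ make the spectrum of $-\Delta+V$ in
$L^2(\Real^d)$ empty? If not, does the spectrum pass within distance
$O(\|V\|_\infty)$ of every point of $[0,\infty)$?}
\end{quote}
The existing theory produces spectrum when $V$ has some structure, such as decay or
periodicity. For a general bounded $V$ we know of no earlier result, in any dimension,
that guarantees even one spectral point. Abstract perturbation theory cannot do so,
because the whole spectrum of $-\Delta$ can be erased by a bounded operator of
arbitrarily small norm (Proposition~\ref{Prop.sharp}).

We answer both questions in all dimensions. The main tool is a converse to the usual
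application of the Birman--Schwinger principle. A small Birman--Schwinger operator
is normally used to exclude spectrum. We use it to produce spectrum.

\subsection{Assumptions and notations}
Inner products are linear in the second argument. The trace and Hilbert--Schmidt
norms are $\|\cdot\|_1$ and $\|\cdot\|_2$. For a closed operator $H$ with domain
$\Dom(H)$, the \emph{essential spectrum} $\sess(H)$ is the set of $z\in\Com$ for which
$H-z$ is not Fredholm. The open disc with centre $E$ and radius $r$ is $D(E,r)$, and
$\dist(E,\emptyset):=\infty$. Potentials are complex-valued unless stated otherwise.

Let $\Hilbert:=L^2(\Real^d;\Com^N)$. A bounded operator $T$ in $\Hilbert$ is called
\emph{quasi-local} if
\[
 \sup\big\{\|[\varphi,T]\| \,:\, \varphi:\Real^d\to[0,1]
 \text{ has Lipschitz constant at most } s\big\}\xrightarrow[s\to0]{}0 .
\]
These operators form a unital $C^*$-algebra $\Alg$, which contains all bounded
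multiplication operators. In particular, $\Alg$ contains the inverse of each of its
boundedly invertible elements.

\begin{Assumption}\label{Ass}
$H_0$ is a self-adjoint operator in $\Hilbert$ with the following properties.
\begin{enumerate}
\item[(a)] $(H_0-i)^{-1}\in\Alg$.
\item[(b)] For every bounded interval $J$,
$\ \sup_{j\in\mathbb{Z}^d}\|\one_{j+[0,1)^d}\,\one_J(H_0)\|_1<\infty$.
\item[(c)] There are cubes $Q_n$ with side lengths $L_n\to\infty$ and a Radon measure
$\nu$ on $\Real$ such that
\[
 \lim_{n\to\infty}L_n^{-d}\tr\big(\one_{Q_n}f(H_0)\one_{Q_n}\big)=\int f\,\der\nu ,
 \qquad f\in C_c(\Real).
\]
\end{enumerate}
\end{Assumption}

We call $\nu$ a \emph{density of states} of $H_0$. Given~(b), any sequence of cubes
with $L_n\to\infty$ has a subsequence for which (c) holds. By~(a) and the
Stone--Weierstrass theorem, $f(H_0)\in\Alg$ for all continuous $f$ vanishing at
infinity.

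\subsection{Our main results}
The first theorem answers the questions above.

\begin{Theorem}\label{Thm.main}
There is an absolute constant $C\geq1$ such that for all $d\geq1$,
$V\in L^\infty(\Real^d)$ and $E\geq0$,
\[
 \dist\big(E,\sess(-\Delta+V)\big)\leq Cd\,\|V\|_\infty .
\]
If $E\geq Cd\,\|V\|_\infty$, the right-hand side can be replaced by $C\|V\|_\infty$.
\end{Theorem}

Thus the spectrum and the essential spectrum are non-empty, and both lie at Hausdorff
distance at most $Cd\,\|V\|_\infty$ from $[0,\infty)$. Constant potentials show that the
dependence on $\|V\|_\infty$ is optimal.

To include singular potentials, let $V\in L^1_{\mathrm{loc}}(\Real^d)$ satisfy
\begin{equation}\label{form}
 \int|V||\psi|^2\leq a\|\nabla\psi\|^2+b\|\psi\|^2,\qquad \psi\in H^1(\Real^d),
\end{equation}
with some $a<1$ and $b\geq0$, and let $H_V$ be the m-sectorial form sum $-\Delta+V$.
Regard $A:=|V|^{1/2}$ and $B:=\overline{\sgn V}\,|V|^{1/2}$ as bounded operators from
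$H^1$ to $L^2$, so that $V=B^*A$ maps $H^1$ to $H^{-1}$. The \emph{Birman--Schwinger
operator} is
\[
 K(z):=A(-\Delta-z)^{-1}B^*,\qquad z\in\Com\setminus[0,\infty).
\]

\begin{Theorem}\label{Thm.BS}
For every $d\geq1$ there is $c_d>0$ such that, for all $V$ satisfying~\eqref{form}, all
$E\geq0$ and all $\eta>0$,
\[
 \|K(E+i\eta)\|\leq c_d\quad\Longrightarrow\quad \sess(H_V)\cap D(E,\eta)\neq\emptyset .
\]
\end{Theorem}

\begin{Corollary}\label{Cor.sing}
Suppose that for every $a>0$ there is $b$ such that \eqref{form} holds. Then
$\dist(E,\sess(H_V))=o(E)$ as $E\to+\infty$. In particular, $\sess(H_V)$ is non-empty
and unbounded.
\end{Corollary}

\begin{proof}
Fix $s>0$ and put $z=E+isE$. Since $\lambda+E\leq(1+2/s)|\lambda-z|$ for
$\lambda\geq0$,
\[
 \|K(z)\|\leq(1+2/s)\,\|A(-\Delta+E)^{-1/2}\|^2\leq(1+2/s)\max(a,b/E).
\]
Choose first $a$ small and then $E$ large, and apply Theorem~\ref{Thm.BS}.
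\end{proof}

The corollary covers, for example, all potentials that are uniformly locally in $L^p$
with $p>\max(1,d/2)$. Both theorems come from the following abstract statement.

\begin{Theorem}\label{Thm.abstract}
There is an absolute constant $C_0$ with the following property. Suppose
Assumption~\ref{Ass}, and let $E\in\Real$, $\eta>0$, $z_0:=E+i\eta$ and
$0<\delta\leq10^{-3}$. Let $H$ be a closed operator such that $z_0\in\rho(H)$,
$(H-z_0)^{-1}\in\Alg$ and
\begin{equation}\label{close}
 \eta\,\big\|(H-z_0)^{-1}-(H_0-z_0)^{-1}\big\|\leq\delta .
\end{equation}
If $\sess(H)\cap D(E,\eta/2)=\emptyset$, then
\begin{equation}\label{ratio}
 \nu\big([E-\eta/8,E+\eta/8]\big)\leq
 C_0\,\delta\log(1/\delta)\ \nu\big([E-2\eta,E+2\eta]\big).
\end{equation}
\end{Theorem}

In Section~\ref{Sec.app} we also apply it to periodic and ergodic Schr\"odinger
operators (Theorem~\ref{Thm.ergodic}) and to Dirac operators (Theorem~\ref{Thm.Dirac}).
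Its proof uses the fact that the boundary of a large cube is negligible compared with
its volume. Hyperbolic space $\Hyper^n$ has no such sets, and there we give a different
argument.

\begin{Theorem}\label{Thm.hyper}
There is an absolute constant $C$ with the following property. Let $n\geq2$,
$H_0:=-\Delta_{\Hyper^n}-(n-1)^2/4$, $V\in L^\infty(\Hyper^n)$ and
$\eps:=\|V\|_\infty$. Then for all $E\in\sigma(H_0)=[0,\infty)$,
\[
 \dist\big(E,\sess(H_0+V)\big)\leq C\,(\eps+\eps^{4/3}).
\]
If $E\geq\eps^2$, the right-hand side can be replaced by $C\eps$.
\end{Theorem}

Finally, Theorem~\ref{Thm.main} needs both the boundedness and the locality of the
perturbation.

\begin{Proposition}\label{Prop.sharp}
Let $d\geq1$ and $\eps>0$.
\begin{enumerate}
\item[\emph{(i)}] For every non-decreasing unbounded $w:[0,\infty)\to(0,\infty)$ there
is a smooth $V$ on $\Real^d$ with $\Re V\geq0$, $|\Im V|\leq\eps$ and
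$|V(x)|\leq w(|x|)$, such that the form sum $-\Delta+V$ has empty spectrum.
\item[\emph{(ii)}] There is an operator $Y$ in $L^2(\Real^d)$ with $\|Y\|\leq2\eps$
such that $-\Delta+Y$ has empty spectrum.
\end{enumerate}
\end{Proposition}

\begin{Remark}
We do not know whether the factor $d$ in Theorem~\ref{Thm.main} or the term
$\eps^{4/3}$ in Theorem~\ref{Thm.hyper} is necessary. We have not tried to optimise the
absolute constants.
\end{Remark}

\subsection{Earlier results}
Enclosures for non-symmetric perturbations of self-adjoint operators are given by Kato
\cite[Sec.~V.4]{Kato} and by Cuenin and Tretter \cite{CT}. In \cite{CT}, existence of
spectrum near a given point of $\sigma(H_0)$ is obtained for symmetric perturbations
and for isolated eigenvalues.

For relatively compact $V$, the essential spectrum is preserved by Weyl's theorem.
Beyond compactness, stability of the spectrum was proved by Kato \cite{Kato66} and by
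Fanelli, Krej\v{c}i\v{r}\'{\i}k and Vega \cite{FKV}. The result closest to
Theorem~\ref{Thm.BS} is due to Hansmann and Krej\v{c}i\v{r}\'{\i}k \cite{HK}. They show
that $\sigma(H_0)\subset\sigma(H_V)$ if $K(z)$ is bounded uniformly over the whole
resolvent set of $H_0$, and they prove spectral stability in $\Hyper^3$ for potentials
subordinate to $H_0$. For $H_0=-\Delta$, a uniform bound implies
$\int|V||\psi|^2\leq C\|\nabla\psi\|^2$, which excludes even non-zero periodic
potentials. Theorem~\ref{Thm.BS} requires smallness at one point only, and its
hypothesis holds for every bounded $V$ once $\eta\geq\|V\|_\infty/c_d$.

For operators with compact resolvent, and hence for the Floquet fibres of periodic
operators, eigenvalues can be counted by the comparison theorems of Markus and Matsaev
\cite{MM}. Counting eigenvalues in large boxes does not by itself settle our question,
since the eigenvalues of truncations may be spurious. In a related direction, Colbrook
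and Marletta \cite{CM} recently showed that dissipative barriers do not hide spectrum
from domain truncations. Their argument controls the perturbation in a Schatten class,
which is impossible for the potentials considered here.

For bounded operators, the failure of lower semicontinuity of the spectrum is classical.
By Herrero's theorem \cite{Herrero}, every normal operator whose spectrum is connected
and contains zero is a norm limit of nilpotents. Proposition~\ref{Prop.sharp}(ii) is an
unbounded analogue. Traces are known to obstruct such approximations in some
$C^*$-algebras \cite{Sk}.

Our proofs borrow several techniques. Opening an artificial spectral gap and studying
the resulting perturbation determinant follows \cite{MM}. We replace the ordinary
determinant by that of Fuglede and Kadison \cite{FK}, taken with respect to a trace per
unit volume \cite{Shubin,Roe}. Its logarithm is a potential of the spectral distribution,
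as in Brown's work \cite{Brown}. In $\Hyper^n$ we combine the Combes--Thomas conjugation
\cite{CoT}, Stein's interpolation method \cite{Stein} and a Carleman estimate. For
related Carleman estimates and for the exponent $4/3$, see \cite{Mazzeo,Meshkov}.
Proposition~\ref{Prop.sharp}(i) uses complex translations, as in the theory of the
Stark effect \cite{AH}.

\subsection{Organisation of the paper}
Section~\ref{Sec.trace} constructs the trace and the determinant, and
Section~\ref{Sec.abstract} proves Theorem~\ref{Thm.abstract}. The Euclidean
applications, including Theorems~\ref{Thm.main} and~\ref{Thm.BS}, are in
Section~\ref{Sec.app}. Section~\ref{Sec.hyper} deals with hyperbolic space, and
Section~\ref{Sec.sharp} contains the examples with empty spectrum.

\section{The trace per unit volume}\label{Sec.trace}
Suppose Assumption~\ref{Ass}. Fix a compact interval $J$, put $P:=\one_J(H_0)$ and define
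\[
 \Blg:=\{T\in\Alg: T=PTP\}+\Com P .
\]
This is a $C^*$-algebra of operators on the range $\Ran(P)$, with unit $P$. If a set
$\Omega$ meets $k$ of the cubes $j+[0,1)^d$, then (b) gives
\begin{equation}\label{local}
 \|\one_\Omega P\|_2^2\leq\|\one_\Omega P\|_1\leq C_J\,k .
\end{equation}
Hence, for a fixed free ultrafilter $\omega$ on the integers $n\geq1$, the formula
\[
 \tau(T):=\lim_{n\to\omega}L_n^{-d}\tr\big(\one_{Q_n}T\one_{Q_n}\big)
\]
defines a positive linear functional on $\Blg$. Its norm is $p:=\tau(P)$.

\begin{Lemma}\label{Lem.trace}
The functional $\tau$ vanishes on compact operators, and $\tau(ST)=\tau(TS)$ for all
$S,T\in\Blg$. Moreover $p\leq\nu(J)$, and $\tau(f(H_0))=\int f\,\der\nu$ for every
continuous $f$ that vanishes outside $J$.
\end{Lemma}

\begin{proof}
The last two claims follow from~(c), using continuous majorants of $\one_J$ for the
first of them. The formula for $\tau$ defines a bounded functional on all bounded
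operators on $\Ran(P)$. It vanishes on finite-rank operators, and hence on compact ones.

For the trace property we may assume that $S,T\in\Alg$. Put
$\varphi_n:=(1-L_n^{-1/2}\dist(\cdot,Q_n))_+$. Quasi-locality gives
$\|[\varphi_n,T]\|\to0$, while \eqref{local} and $T=PTP$ give
$\|[\varphi_n,T]\|_1=O(L_n^d)$. Therefore $\|[\varphi_n,T]\|_2^2=o(L_n^d)$. The support of
$\varphi_n-\one_{Q_n}$ meets $O(L_n^{d-1/2})$ unit cubes, so \eqref{local} also gives
$\|[\varphi_n-\one_{Q_n},T]\|_2^2=o(L_n^d)$. Thus $\|[\one_{Q_n},T]\|_2^2=o(L_n^d)$, and
the same holds for $S$. Writing $\pi_n:=\one_{Q_n}$, we obtain
\[
 \big|\tr(\pi_nST\pi_n)-\tr(\pi_nS\pi_nT\pi_n)\big|
 \leq\|[\pi_n,S]\|_2\,\|[\pi_n,T]\|_2=o(L_n^d).
\]
The second trace on the left is symmetric in $S$ and $T$, which proves the claim.
\end{proof}

Assume $p>0$, so that $\Ran(P)$ is infinite-dimensional. By Lemma~\ref{Lem.trace},
$\tau$ descends to the image of $\Blg$ in the Calkin algebra of $\Ran(P)$. If $T\in\Blg$
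is Fredholm on $\Ran(P)$, its class is invertible in the Calkin algebra, and hence in
this $C^*$-subalgebra. We can therefore define the logarithm of the Fuglede--Kadison
determinant,
\[
 \ell(T):=\tfrac12\,\tau\big(\log(T^*T)\big),
\]
where the functional calculus is applied to the class of $T^*T$. We recall its basic
properties \cite{FK}, with their proof.

\begin{Lemma}\label{Lem.det}
Let all operators below belong to $\Blg$ and be Fredholm on $\Ran(P)$.
\begin{enumerate}
\item[\emph{(i)}] $\ell(T)\leq p\log\|T\|$. If $T$ is invertible, then
$\ell(T)\geq-p\log\|T^{-1}\|$.
\item[\emph{(ii)}] Along a $C^1$ path,
$\frac{\der}{\der s}\ell(T_s)=\Re\tau(T_s^{-1}\dot T_s)$, where the inverse is taken
modulo compact operators.
\item[\emph{(iii)}] If $T(\zeta)$ is holomorphic in a disc, then $\ell(T(\zeta))$ is
harmonic there.
\end{enumerate}
\end{Lemma}

\begin{proof}
Part~(i) follows from the positivity of $\tau$. For positive invertible $X$ we have
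$\log X=\int_0^\infty[(1+t)^{-1}-(X+t)^{-1}]\,\der t$. Differentiating and using the
trace property gives $\frac{\der}{\der s}\tau(\log X_s)=\tau(X_s^{-1}\dot X_s)$. The choice
$X_s=T_s^*T_s$ yields~(ii). By~(ii), $\ell(T(\zeta))$ is the real part of a primitive of
the holomorphic function $\tau(T(\zeta)^{-1}T'(\zeta))$, which proves~(iii).
\end{proof}

\section{Proof of the abstract theorem}\label{Sec.abstract}
Replacing $H_0$ and $H$ by $(H_0-E)/\eta$ and $(H-E)/\eta$, and transporting $\nu$
accordingly, we may assume that $E=0$ and $\eta=1$. Put
\[
 I:=[-\tfrac18,\tfrac18],\qquad J:=[-2,2],\qquad
 R_0:=(H_0-i)^{-1},\qquad R:=(H-i)^{-1},
\]
so that $\|R-R_0\|\leq\delta$. We may assume that $\nu(I)>0$, and then $p>0$.
Throughout the proof $|\zeta|<1/2$, and $C$ denotes absolute constants.

\medskip
\textbf{Step 1} (an artificial gap). Let $\chi(x):=\min(1,(2-|x|)_+)$. We write $\chi$
also for the operator $\chi(H_0)\in\Alg$, which satisfies $\chi=P\chi P$. Set
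\[
 g(x,\zeta):=x-\zeta-i\chi(x)^2,\qquad W:=i-\zeta-i\chi^2 .
\]
Taking the imaginary part for $|x|\leq1$ and the real part for $|x|\geq1$, we find
\begin{equation}\label{g}
 |g(x,\zeta)|\geq\tfrac12\max(1,|x|),\qquad x\in\Real .
\end{equation}
Since $1+WR_0=g(H_0,\zeta)R_0$, it follows that $\|(1+WR_0)^{-1}\|\leq3$. As
$\|W\|\leq3/2$ and $\delta\leq10^{-3}$, the operator $1+WR$ is invertible too, and
$\|(1+WR)^{-1}\|\leq4$. On $\Ran(P)$ define
\[
 M(\zeta):=1+i\chi R(1+WR)^{-1}\chi,\qquad M_0(\zeta):=1+i\chi R_0(1+WR_0)^{-1}\chi .
\]
These are holomorphic functions with values in $\Blg$. The operators $W$ and $R_0$
commute, and
\[
 R(1+WR)^{-1}-R_0(1+WR_0)^{-1}=(1+R_0W)^{-1}(R-R_0)(1+WR)^{-1}.
\]
Hence
\begin{equation}\label{MM0}
 \|M(\zeta)-M_0(\zeta)\|\leq12\,\delta .
\end{equation}
Moreover, $M_0(\zeta)=m(H_0,\zeta)$ with
\[
 m(x,\zeta):=1+\frac{i\chi(x)^2}{g(x,\zeta)}=\frac{x-\zeta}{g(x,\zeta)} .
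\]
By \eqref{g} and the bound $|g|\leq4$ for $x\in J$,
\begin{equation}\label{m}
 \tfrac14|\Im\zeta|\leq|m(x,\zeta)|\leq3,\qquad x\in J.
\end{equation}

\medskip
\textbf{Step 2} (the Birman--Schwinger principle). On $\Dom(H)$ we have
\[
 H-\zeta=\big(1+WR+i\chi^2R\big)(H-i)
 =\big(1+i\chi^2R(1+WR)^{-1}\big)(1+WR)(H-i).
\]
By hypothesis $H-\zeta$ is Fredholm, and the last two factors are bijective. So the first
factor is Fredholm. For bounded $X$ and $Y$, the operator $1+XY$ is invertible modulo
compact operators if and only if $1+YX$ is. Consequently $M(\zeta)$ is Fredholm on
$\Ran(P)$, and by Lemma~\ref{Lem.det}(iii) the function
\[
 u(\zeta):=\ell(M(\zeta))
\]
is harmonic in the whole disc $|\zeta|<1/2$.

\medskip
\textbf{Step 3} (comparison of determinants). For non-real $\zeta$, the function
$\log|m(\cdot,\zeta)|$ is continuous and vanishes outside $J$. By Lemma~\ref{Lem.trace},
\begin{equation}\label{u0}
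 u_0(\zeta):=\ell(M_0(\zeta))
 =\int_J\big(\log|x-\zeta|-\log|g(x,\zeta)|\big)\,\der\nu(x).
\end{equation}
Put $y:=|\Im\zeta|$, and suppose first that $y\geq96\,\delta$. By \eqref{MM0} and
\eqref{m}, all operators on the segment from $M_0(\zeta)$ to $M(\zeta)$ are invertible,
and their inverses have norm at most $8/y$. Lemma~\ref{Lem.det}(ii) gives
\begin{equation}\label{far}
 |u(\zeta)-u_0(\zeta)|\leq96\,p\,\delta/y,\qquad y\geq96\,\delta .
\end{equation}
The point $\zeta=i/4$ lies in this region, so $\|M(i/4)^{-1}\|\leq32$ and
$u(i/4)\geq-p\log32$. On the other hand, $\|M(\zeta)\|\leq4$, so $u\leq p\log4$ in the
entire disc. Harnack's inequality for the non-negative harmonic function $p\log4-u$ shows
that $|u|\leq Cp$ for $|\zeta|\leq1/4$. Together with \eqref{m}, this gives
\begin{equation}\label{near}
 |u(\zeta)-u_0(\zeta)|\leq Cp\log(4/y),\qquad |\zeta|\leq1/4,\quad y>0.
\end{equation}
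Let $\langle\cdot\rangle_r$ denote the mean over the circle $|\zeta|=r$. Using
\eqref{far} where $y\geq96\,\delta$ and \eqref{near} elsewhere, we obtain
\begin{equation}\label{mean}
 \langle|u-u_0|\rangle_r\leq Cp\,\delta\log(1/\delta),\qquad r\in\{\tfrac18,\tfrac14\}.
\end{equation}

\medskip
\textbf{Step 4} (conclusion). Since $u$ is harmonic,
$\langle u\rangle_{1/4}=\langle u\rangle_{1/8}$. By \eqref{g}, the function
$\zeta\mapsto\log|g(x,\zeta)|$ is harmonic too, while the mean of $\log|x-\zeta|$ over
$|\zeta|=r$ equals $\log\max(|x|,r)$. Thus \eqref{u0} gives
\[
 \langle u_0\rangle_{1/4}-\langle u_0\rangle_{1/8}
 =\int_J\log\frac{\max(|x|,1/4)}{\max(|x|,1/8)}\,\der\nu(x)\geq\nu(I)\log2 .
\]
By \eqref{mean}, the left-hand side is at most $Cp\,\delta\log(1/\delta)$. Since
$p\leq\nu(J)$, this proves \eqref{ratio}. \qed

\section{Applications in the Euclidean spaces}\label{Sec.app}
For $\varrho>0$, fix $\delta(\varrho)\in(0,10^{-3}]$ such that
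$C_0\,\delta(\varrho)\log(1/\delta(\varrho))<\varrho$, and put
$\Lambda(\varrho):=1+1/\delta(\varrho)$. We shall use the condition
\begin{equation}\label{doubling}
 \nu\big([E-\eta/8,E+\eta/8]\big)\geq\varrho\ \nu\big([E-2\eta,E+2\eta]\big)>0 .
\end{equation}

\begin{Corollary}\label{Cor.bounded}
Suppose Assumption~\ref{Ass} and \eqref{doubling}. If $V\in\Alg$ and
$\Lambda(\varrho)\|V\|\leq\eta$, then $\sess(H_0+V)$ meets $D(E,\eta/2)$.
\end{Corollary}

\begin{proof}
With $R_0:=(H_0-z_0)^{-1}$ we have $(H_0+V-z_0)^{-1}=(1+R_0V)^{-1}R_0\in\Alg$. The
left-hand side of \eqref{close} is at most $\|V\|/(\eta-\|V\|)\leq\delta(\varrho)$. By
\eqref{doubling}, inequality \eqref{ratio} fails for $\delta=\delta(\varrho)$, so
Theorem~\ref{Thm.abstract} gives the claim.
\end{proof}

\subsection{Schr\"odinger operators}

\begin{Lemma}\label{Lem.Schr}
\begin{enumerate}
\item[\emph{(i)}] If $V$ satisfies \eqref{form} and $z\in\rho(H_V)$, then
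$(H_V-z)^{-1}\in\Alg$.
\item[\emph{(ii)}] If $V_0$ is real and bounded, then $H_0=-\Delta+V_0$ satisfies
\emph{(a)} and \emph{(b)} of Assumption~\ref{Ass}.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) Both $R:=(H_V-z)^{-1}$ and $R^*$ map $L^2$ boundedly into $H^1$. Let $h$ be the form
of $H_V-z$, and put $u:=Rf$ and $v:=R^*g$. For bounded real Lipschitz $\varphi$,
\[
 (g,[\varphi,R]f)=h(v,\varphi u)-h(\varphi v,u)
 =\int\nabla\varphi\cdot(u\nabla\bar v-\bar v\nabla u).
\]
Hence $\|[\varphi,R]\|$ is bounded by a constant times $\|\nabla\varphi\|_\infty$.

(ii) Property~(a) follows from~(i). For~(b) we use the standard factorisation
\cite[Sec.~B.9]{Simon}. With $w_j(x):=(1+|x-j|)^d$,
\[
 \one_{j+[0,1)^d}\,\one_J(H_0)
 =\big(\one_{j+[0,1)^d}\,e^{-H_0}w_j\big)\big(w_j^{-1}e^{-H_0}\big)
 \big(e^{2H_0}\one_J(H_0)\big).
\]
The kernel of $e^{-H_0}$ is bounded by
$e^{\|V_0\|_\infty}(4\pi)^{-d/2}e^{-|x-y|^2/4}$. So the first two factors are
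Hilbert--Schmidt uniformly in $j$, and the third is bounded.
\end{proof}

For $H_0=-\Delta$, the measure $\nu$ is a positive multiple of
$\lambda^{d/2-1}\der\lambda$ on $(0,\infty)$. If $E\geq4d\eta$, this density varies on
$[E-2\eta,E+2\eta]$ by a factor of at most $(1+\frac{2}{2d-1})^{d/2}\leq e$. Therefore
\begin{equation}\label{free}
 \text{\eqref{doubling} holds with } \varrho=1/(16e) \text{ whenever } E\geq4d\eta .
\end{equation}
The quotient of the two measures in \eqref{doubling} is a continuous positive function of
$E/\eta\in[0,\infty)$. Hence \eqref{doubling} holds for all $E\geq0$ and $\eta>0$ with
some $\varrho=\varrho_d>0$.

\begin{proof}[Proof of Theorem~\ref{Thm.main}]
We may assume that $V\neq0$. Put $\Lambda:=\Lambda(1/(16e))$ and
$\eta:=\Lambda\|V\|_\infty$. By \eqref{free} and Corollary~\ref{Cor.bounded}, every
$E\geq4d\eta$ is within distance $\eta/2$ of $\sess(-\Delta+V)$. Every $E\geq0$ is then
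within distance $4d\eta+\eta/2$ of this set. The theorem follows with $C:=5\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm.BS}]
Put $z_0:=E+i\eta$ and $R_0(z):=(-\Delta-z)^{-1}$, and suppose that $k:=\|K(z_0)\|<1$.
The operator $-\Delta+B^*A-z_0:H^1\to H^{-1}$ is then invertible. Thus
$z_0\in\rho(H_V)$, and we have the usual resolvent formula (cf.~\cite{Kato66,HK})
\begin{equation}\label{resolvent}
 (H_V-z_0)^{-1}-R_0(z_0)=-R_0(z_0)B^*\,(1+K(z_0))^{-1}AR_0(z_0).
\end{equation}
Let $\tilde K:=AR_0(z_0)A^*=K(z_0)\,\overline{\sgn V}$, so that $\|\tilde K\|\leq k$. For
$X_\pm:=AR_0(E\pm i\eta)$, the first resolvent identity gives
\[
 \tilde K-\tilde K^*=2i\eta\,X_+X_+^*=2i\eta\,X_-X_-^* .
\]
Hence $\eta\|X_\pm\|^2\leq k$. Since $R_0(z_0)B^*=X_-^*\sgn V$, formula
\eqref{resolvent} shows that the left-hand side of \eqref{close} is at most $k/(1-k)$.
This does not exceed $\delta(\varrho_d)$ if $k\leq c_d:=\delta(\varrho_d)/2$. By
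Lemma~\ref{Lem.Schr}(i), Theorem~\ref{Thm.abstract} applies to $H=H_V$, and it shows that
$\sess(H_V)$ meets $D(E,\eta/2)$.
\end{proof}

\subsection{Periodic and ergodic backgrounds}

\begin{Theorem}\label{Thm.ergodic}
Let $V_0$ be real and bounded, and let $\nu$ be a density of states of
$H_0=-\Delta+V_0$. For every compact $\Sigma\subset\supp\nu$ and every $r>0$ there is
$\eps>0$ such that
\[
 \|V\|_\infty\leq\eps\quad\Longrightarrow\quad
 \dist\big(E,\sess(H_0+V)\big)<r\quad\text{for all } E\in\Sigma .
\]
\end{Theorem}

\begin{proof}
Cover $\Sigma$ by finitely many discs $D(E_j,r/2)$ with $E_j\in\Sigma$. Since
$E_j\in\supp\nu$, condition \eqref{doubling} holds at all $E_j$ with $\eta=r$ and a common
$\varrho>0$. Apply Corollary~\ref{Cor.bounded} with $\eps:=r/\Lambda(\varrho)$.
\end{proof}

If $V_0$ is periodic or uniformly almost periodic, or almost any realisation of a bounded
ergodic potential, then the density of states along centred cubes exists and
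$\supp\nu=\sigma(H_0)$ \cite{Shubin,PF}. In these cases the spectrum is therefore
continuous at $H_0$, locally in the Hausdorff sense, with respect to arbitrary bounded
complex potentials.

\subsection{Dirac operators}
Let $\alpha_1,\dots,\alpha_d,\beta$ be anticommuting Hermitian unitary $N\times N$
matrices. For $m\geq0$ let $H_0:=-i\alpha\cdot\nabla+m\beta$ with domain
$H^1(\Real^d;\Com^N)$.

\begin{Theorem}\label{Thm.Dirac}
There is $C_d$, depending only on $d$, such that
$\dist(E,\sess(H_0+V))\leq C_d\|V\|_\infty$ for every bounded matrix-valued potential $V$
and every $E\in\sigma(H_0)=(-\infty,-m]\cup[m,\infty)$.
\end{Theorem}

\begin{proof}
Property~(a) follows from $[H_0,\varphi]=-i\alpha\cdot\nabla\varphi$. Property~(b)
follows from $H_0^2=-\Delta+m^2$ and Lemma~\ref{Lem.Schr}(ii). The measure $\nu$ is even,
and $\nu([0,\lambda])=c\,(\lambda^2-m^2)_+^s$ with $s:=d/2$ and some $c>0$. By
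Corollary~\ref{Cor.bounded}, it suffices to verify \eqref{doubling} for all $E\geq m$ and
$\eta>0$, with $\varrho$ depending only on $d$.

Put $a:=E^2-m^2$ and $b:=E\eta+\eta^2$. For $0\leq x<y$, the difference $y^s-x^s$ is
comparable to $(y-x)y^{s-1}$, with constants depending only on $s$. On the one hand,
\[
 \nu([E,E+\eta/8])=c\,\big((a+b')^s-a^s\big)\quad\text{with}\quad b/64\leq b'\leq b,
\]
which is comparable to $c\,b\,(a+b)^{s-1}$. On the other hand, since $\nu$ is even,
\[
 \nu([E-2\eta,E+2\eta])\leq2\,\nu([(E-2\eta)_+,E+2\eta])=2c\,(y^s-x^s)
\]
with $y=a+4b$ and $0<y-x\leq8b$. This is at most a constant times $c\,b\,(a+b)^{s-1}$.
\end{proof}

\section{Schr\"odinger operators in hyperbolic space}\label{Sec.hyper}
We realise $\Hyper^n$ as $\Real^{n-1}_x\times\Real_t$ with the metric
$\der t^2+e^{2t}\der x^2$. Multiplication by $e^{(n-1)t/2}$ maps $L^2(\Hyper^n)$
unitarily onto $L^2(\Real^n)$ and transforms $H_0$ into
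\[
 H_0=-\partial_t^2-e^{-2t}\Delta_x .
\]
The space $C_0^\infty(\Real^n)$ is a core, and $\|\partial_tv\|\leq\|H_0^{1/2}v\|$. For
$\theta\in\Com$ put
\[
 H_0(\theta):=H_0+2\theta\partial_t-\theta^2,\qquad \Dom(H_0(\theta)):=\Dom(H_0).
\]
This operator acts as $e^{\theta t}H_0e^{-\theta t}$ on test functions. We write
$H:=H_0+V$ and assume, as we may, that $\eps=\|V\|_\infty>0$.

The first lemma is a Carleman estimate. It is the only place where negative curvature is
essential.

\begin{Lemma}\label{Lem.Carleman}
For $\kappa>0$, $E\geq0$ and $v\in\Dom(H_0)$,
\[
 \|(H_0(\kappa)-E)v\|\geq\gamma\|v\|,\qquad
 \gamma^2:=\min(\kappa,\kappa^2)\,(\kappa^2+E).
\]
\end{Lemma}

\begin{proof}
It is enough to consider $v\in C_0^\infty$. Put $\mu:=\kappa^2+E$ and
$q:=\min(\kappa,\kappa^2)\leq\mu$. Integration by parts gives
$\Re((H_0-\mu)v,\partial_tv)=\|e^{-t}\nabla_xv\|^2$. Hence
\begin{align*}
 \|(H_0(\kappa)-E)v\|^2
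 &=\|(H_0-\mu)v\|^2+4\kappa^2\|\partial_tv\|^2+4\kappa\|e^{-t}\nabla_xv\|^2\\
 &\geq\frac q\mu\Big(\|(H_0-\mu)v\|^2+4\mu\,(v,H_0v)\Big)
 =\frac q\mu\,\|(H_0+\mu)v\|^2\geq q\mu\,\|v\|^2 . \qedhere
\end{align*}
\end{proof}

For $f,g\in C_0^\infty(\Real^n)$, $\theta\in\Com$ and $z\in\rho(H)$, define the
holomorphic function
\[
 F_{f,g}(\theta,z):=\big(e^{\bar\theta t}g,(H-z)^{-1}e^{-\theta t}f\big).
\]
For real $\kappa$, let $\mathcal{N}(\kappa,z)\in[0,\infty]$ be the supremum of
$|F_{f,g}(\kappa,z)|$ over $\|f\|=\|g\|=1$. Since $e^{ist}$ is unitary for real $s$,
\begin{equation}\label{N}
 |F_{f,g}(\theta,z)|\leq\mathcal{N}(\Re\theta,z)\,\|f\|\|g\| .
\end{equation}
The next lemma shows that a hole in the spectrum forces exponential decay of the
resolvent, at a rate that does not depend on the size of the resolvent in the hole.

\begin{Lemma}\label{Lem.decay}
Let $E\geq0$ and $r\geq8\eps$, and suppose that $\overline{D(E,r)}\subset\rho(H)$. Then
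\begin{equation}\label{kappa}
 \mathcal{N}(\kappa,E)<\infty\qquad\text{for}\qquad\kappa:=\frac{r}{64\sqrt{E+r}} .
\end{equation}
\end{Lemma}

\begin{proof}
Let $|z-E|=r$ and $|\Im z|\geq r/2$. Then $\|(H_0-z)^{-1}\|\leq2/r$ and
\[
 \|\partial_t(H_0-z)^{-1}\|\leq\sup_{\lambda\geq0}\frac{\sqrt\lambda}{|\lambda-z|}
 \leq\sqrt{\frac2r}+\frac{2\sqrt{E+r}}{r}\leq\frac{4\sqrt{E+r}}{r}.
\]
For complex $\theta$ with $|\theta|\leq2\kappa$, it follows that
\[
 \|(V+2\theta\partial_t-\theta^2)(H_0-z)^{-1}\|
 \leq\tfrac14+\tfrac14+\tfrac1{512}<\tfrac34 .
\]
So $H_0(\theta)+V-z$ has an inverse of norm at most $8/r$, which is holomorphic in
$\theta$. The identity $F_{f,g}(\theta,z)=(g,(H_0(\theta)+V-z)^{-1}f)$ holds for
imaginary $\theta$ by unitary equivalence, and hence for all $|\theta|\leq2\kappa$ by
analyticity. Consequently,
\begin{equation}\label{arc}
 \mathcal{N}(\theta,z)\leq8/r\qquad
 \text{for}\quad 0\leq\theta\leq2\kappa,\quad |z-E|=r,\quad |\Im z|\geq r/2 .
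\end{equation}

The arcs in \eqref{arc} make up two thirds of the circle. We can therefore choose a smooth
function $\psi$ on the circle that takes values in $[0,1]$, vanishes outside these arcs
and has mean $1/2$. Let $\Theta$ be the function that is holomorphic in $D(E,r)$,
continuous on its closure, and satisfies $\Re\Theta=2\kappa\psi$ on the circle and
$\Theta(E)=\kappa$.

On the arcs we use \eqref{N} and \eqref{arc}. On the rest of the circle $\Re\Theta=0$, and
$\mathcal{N}(0,z)=\|(H-z)^{-1}\|$ is bounded there. The maximum principle for
$z\mapsto F_{f,g}(\Theta(z),z)$ gives
\[
 \mathcal{N}(\kappa,E)\leq\max\Big(8/r,\ \max_{|z-E|=r}\|(H-z)^{-1}\|\Big)<\infty .\qedhere
\]
\end{proof}

The last lemma, a standard limit operator argument, passes from the spectrum to the
essential spectrum.

\begin{Lemma}\label{Lem.limit}
There is a potential $V_\infty$ such that $\|V_\infty\|_\infty\leq\eps$ and
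$\sigma(H_0+V_\infty)\subset\sess(H)$.
\end{Lemma}

\begin{proof}
The unitary translations $(U_jv)(x,t):=v(x+je_1,t)$ commute with $H_0$, and
$U_j^{-1}\to0$ weakly. Along a subsequence, $V_j:=U_jVU_j^{-1}$ converges weak-$*$ in
$L^\infty$ to some $V_\infty$. Put $H_j:=H_0+V_j$ and $H_\infty:=H_0+V_\infty$, and fix
$b>\eps$.

For $u\in L^2$, the functions $(V_j-V_\infty)u$ tend to zero weakly and are dominated by
$2\eps|u|$. Since $(H_0+b)^{-1}\one_\Omega$ is compact for bounded $\Omega$, we get
$(H_0+b)^{-1}(V_j-V_\infty)u\to0$. The resolvent identity now shows that
$(H_j+b)^{-1}\to(H_\infty+b)^{-1}$ strongly.

Let $z\in\sigma(H_\infty)$ and $s>0$. Complex conjugation intertwines $H_\infty$ and its
adjoint, so $H_\infty-z$ is not bounded below. Choose a unit vector $u$ with
$\|(H_\infty-z)u\|\leq s$. Then $u_j:=(H_j+b)^{-1}(H_\infty+b)u$ satisfies $u_j\to u$ and
$(H_j-z)u_j\to(H_\infty-z)u$. The vectors $v_j:=U_j^{-1}u_j$ thus tend to zero weakly,
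with $\|v_j\|\to1$ and $\limsup\|(H-z)v_j\|\leq s$.

If $H-z$ were Fredholm, we would have $\|v\|\leq C_z\|(H-z)v\|+\|\Pi v\|$ on $\Dom(H)$,
where $\Pi$ is the finite-rank orthogonal projection onto its kernel. This would give
$1\leq C_zs$ for every $s>0$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm.hyper}]
By Lemma~\ref{Lem.limit}, it suffices to prove the theorem with $\sigma$ in place of
$\sess$. Suppose that $\overline{D(E,r)}\subset\rho(H)$ for some $r\geq8\eps$. Let $\kappa$
be given by \eqref{kappa} and $\gamma$ by Lemma~\ref{Lem.Carleman}. We claim that
\begin{equation}\label{claim}
 \gamma\leq2\eps .
\end{equation}

Assume the contrary, and let $f\in C_0^\infty$. By Lemma~\ref{Lem.decay}, the function
$v:=e^{\kappa t}(H-E)^{-1}e^{-\kappa t}f$ belongs to $L^2$. It solves
$(H_0(\kappa)+V-E)v=f$ in the sense of distributions.

We check that $v\in\Dom(H_0)$. For large $b$, both operators
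$H_0(\pm\kappa)+b:\Dom(H_0)\to L^2$ are bijective and have $C_0^\infty$ as a core. Choose
$v'\in\Dom(H_0)$ such that $(H_0(\kappa)+b)v'$ equals the $L^2$ function
$(H_0(\kappa)+b)v$. Then $v-v'$ is orthogonal to the dense subspace
$(H_0(-\kappa)+b)C_0^\infty$, so $v=v'$.

Lemma~\ref{Lem.Carleman} now gives $\gamma\|v\|\leq\|f\|+\eps\|v\|$. Thus
$\mathcal{N}(\kappa,E)\leq(\gamma-\eps)^{-1}<1/\eps$. The symmetry
$(g,(H-E)^{-1}f)=(\bar f,(H-E)^{-1}\bar g)$ shows that
$\mathcal{N}(-\kappa,E)=\mathcal{N}(\kappa,E)$. Each $F_{f,g}(\cdot,E)$ is bounded in the
strip $|\Re\theta|\leq\kappa$, so \eqref{N} and the three lines theorem yield
\[
 \|(H-E)^{-1}\|\leq\mathcal{N}(\kappa,E)<1/\eps .
\]
But then $H_0-E=(H-E)-V$ is invertible, although $E\in\sigma(H_0)$. This
proves~\eqref{claim}.

Put $c:=1/8192$. If $E\geq r$, then $\kappa^2E\geq cr^2$. If $E\leq r$, then
$\kappa^2\geq cr$. In both cases $\kappa^2(\kappa^2+E)\geq c^2r^2$, and so
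\[
 4\eps^2\geq\gamma^2\geq c^2r^2\min(1,1/\kappa)
 \geq c^2\min\big(r^2,\ r\sqrt{E+r}\big).
\]
For a sufficiently large absolute constant $C$, this is impossible when
$r=C(\eps+\eps^{4/3})$. It is also impossible when $r=C\eps$ and $E\geq\eps^2$. Hence the
closed discs of these radii meet $\sigma(H)$.
\end{proof}

\section{Perturbations with empty spectrum}\label{Sec.sharp}

\subsection*{Proof of Proposition~\ref{Prop.sharp}(i)}
Choose $1<r_1<r_2<\dots\to\infty$ such that $w(r_j-1)\geq(j+1)w(0)$. Put $s_j:=2^jr_j$ and
$a:=\min(w(0),\eps/4)/d$, and define
\[
 f(\xi):=a\sum_{j=1}^\infty\frac{\xi}{\xi+s_j},\qquad\Re\xi>0 .
\]
We have $|\xi+s_j|^2\geq|\xi|^2+s_j^2$. The $j$-th fraction therefore has modulus at most
$\min(1,|\xi|/s_j)$, imaginary part of modulus at most $\min(|\xi|/s_j,s_j/|\xi|)$, and
derivative of modulus at most $1/s_j$. Its real part is non-negative, and it is at least
$1/2$ when $|\xi|\geq s_j$. Since $s_{j+1}\geq2s_j$, summation gives
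\begin{gather*}
 |f(\xi)|\leq a\,\big(1+\#\{j:r_j\leq|\xi|\}\big),\qquad
 |\Im f|\leq4a,\qquad |f'|\leq a,\\
 \Re f(\xi)\geq\tfrac a2\,\#\{j:s_j\leq|\xi|\} .
\end{gather*}
For $\Re\theta>0$ let $V_\theta(x):=\sum_{k=1}^df(\theta+ix_k)$, and put $V:=V_1$. As
$|1+ix_k|\leq1+|x|$, this potential satisfies the required bounds.

Let $H_\theta$ be the form sum $-\Delta+V_\theta$. Since $\Re V_1\to\infty$ at infinity,
the m-accretive operator $H_1$ has compact resolvent. The function
$\theta\mapsto V_\theta-V_1$ is holomorphic with values in $L^\infty$. Fix $z\in\Com$ and
write
\[
 H_\theta-z=\big(1+(V_\theta-V_1-z-1)(H_1+1)^{-1}\big)(H_1+1).
\]
For large real $\theta$ we have $\Re V_\theta\geq\Re z+1$, and hence
$z\in\rho(H_\theta)$. By the analytic Fredholm theorem, the set
$\{\theta:z\in\sigma(H_\theta)\}$ is discrete in the half-plane. On the other hand, for
real $s$ the operators $H_{\theta+is}$ and $H_\theta$ are unitarily equivalent, by the
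translation $x\mapsto x+s(1,\dots,1)$. So this set is a union of vertical lines, and it
must be empty. In particular $z\in\rho(H_1)$. \qed

\subsection*{Proof of Proposition~\ref{Prop.sharp}(ii)}
Take an operator $H_1$ from part~(i), and let $\lambda_1$ be the lowest eigenvalue of its
real part. Consider the orthogonal sum
\[
 T:=\bigoplus_{j=0}^\infty\bigoplus_{k=0}^\infty\,(H_1-\lambda_1+j\eps).
\]
Every summand has empty spectrum. For fixed $z$, the resolvents of the summands do not
depend on $k$, and they have norm at most $1$ once $j\eps\geq\Re z+1$. Hence
$\sigma(T)=\emptyset$.

Write $T=S+iS'$, where $S\geq0$ is self-adjoint and $\|S'\|\leq\eps$. Every $j\eps$ with
$j\geq0$ is an eigenvalue of $S$ of infinite multiplicity. Let
$h(\lambda):=\eps\lfloor\lambda/\eps\rfloor$. The operators $h(S)$ and $h(-\Delta)$ both
have spectrum $\{0,\eps,2\eps,\dots\}$, with all multiplicities countably infinite. So
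there is a unitary $U$ with $Uh(S)U^*=h(-\Delta)$. Then $UTU^*=-\Delta+Y$, where
\[
 Y:=U\big(S-h(S)\big)U^*-\big(-\Delta-h(-\Delta)\big)+iUS'U^* .
\]
The first two terms form the difference of two self-adjoint operators with spectra in
$[0,\eps]$. Therefore $\|Y\|\leq2\eps$. \qed

\end{document}
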